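\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=28mm]{geometry}

\counterwithout{subsection}{section}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=1pt}

\newcommand{\rL}{\mathbf L}
\newcommand{\ZFC}{\mathbf{ZFC}}
\newcommand{\dP}{\mathbb P}
\newcommand{\dB}{\mathbb B}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\sq}{\subseteq}
\newcommand{\res}{{\restriction}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ang}[1]{\langle#1\rangle}
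\newcommand{\bv}[1]{[\![#1]\!]}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\lh}{lh}

\title{Projective uniformization, in any pattern,\\ does not imply a definable wellordering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We define a cardinal-preserving generic extension of $\rL$ in which $\Sigma^1_n$ uniformization holds for all $n\ge2$, so that $\Delta^1_n$ is a basis for $\Sigma^1_n$, while no wellordering of the reals is definable from reals and ordinals. We do the same for every pattern of uniformization in the projective hierarchy allowed by the three classical laws. In particular, the uniformization pattern of projective determinacy is consistent relative to $\ZFC$ alone.
\end{abstract}

{\small\tableofcontents}

\subsection{Introduction}

A pointclass $\Gamma$ has the \emph{uniformization property} if every binary relation on the reals in $\Gamma$ includes a function in $\Gamma$ with the same domain. Three laws on this property are classical theorems of $\ZFC$, for both the lightface and the boldface classes; see \cite{kechris,mosch}.
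\begin{itemize}[itemsep=0pt]
\item $\Pi^1_1$ has the property (Kond\^o).
\item If $\Pi^1_n$ has it, then so does $\Sigma^1_{n+1}$.
\item $\Sigma^1_n$ and $\Pi^1_n$ do not both have it.
\end{itemize}
The lightface property implies the boldface one, by means of a universal set. Lightface $\Sigma^1_n$ uniformization also implies that every non-empty $\Sigma^1_n$ set of reals has a $\Delta^1_n$ element.

In $\rL$ every class $\Sigma^1_n$, $n\ge2$, has the uniformization property, because of the canonical wellordering \cite{addison}. Kanovei and Lyubetsky \cite{KL} showed that one consequence of this can hold without a lightface projective wellordering. In their generic extension of $\rL$, every non-empty lightface projective set has a lightface projective element (the full basis theorem). Their argument finds a $\Delta^1_{n+1}$ element in a $\Sigma^1_n$ set and does not treat real parameters. Their model also has an ordinal definable wellordering, since its generic reals are ordinal definable.

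It is natural to ask whether uniformization itself can hold at all levels with no definable wellordering whatever, and without large cardinals. One may also ask on which side of each level it can hold. We answer both questions.

Call a pair $S,P$ of sets of positive integers \emph{admissible} if $1\in P$, $S\cap P=\varnothing$, and $n\in P$ implies $n+1\in S$. These are just the three laws.

\begin{theorem}\label{mt}
Let $S,P\in\rL$ be an admissible pair. There is a cardinal-preserving generic extension of $\rL$ in which the following hold for all $n\ge1$:
\begin{enumerate}[label=\textup{(\Roman*)}]
\item if $n\in S$, resp.\ $n\in P$, then $\Sigma^1_n$, resp.\ $\Pi^1_n$, has the uniformization property, lightface and boldface;
\item if $n\notin S$, resp.\ $n\notin P$, then $\Sigma^1_n$, resp.\ $\Pi^1_n$, has neither the lightface nor the boldface uniformization property;
\item no wellordering of the reals is definable from reals and ordinals.
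\end{enumerate}
There is also a CCC extension of $\rL$ which satisfies \textup{(I)}, \textup{(II)} and GCH, and has no boldface projective wellordering of the reals.
\end{theorem}

Thus the three laws are the only restrictions on which projective classes have the uniformization property. Two cases deserve a separate statement.

\begin{corollary}
If $\ZFC$ is consistent, then so is $\ZFC$ with \textup{(III)} and either of the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Sigma^1_n$ uniformization holds for all $n\ge2$. Hence, for every real $a$, every non-empty $\Sigma^1_n(a)$ set of reals has a $\Delta^1_n(a)$ element.
\item $\Pi^1_{2k+1}$ and $\Sigma^1_{2k+2}$ uniformization hold for all $k\ge0$.
\end{enumerate}
\end{corollary}

Two further strengthenings are ruled out. The basis theorem in (a) cannot be extended to ordinal definable sets: if every non-empty OD set of reals has an OD element, then all reals are OD, contrary to (III). And (III) cannot be replaced in (a) or (b) by the measurability and Baire property of all projective sets, since that combination has large cardinal strength \cite{woodin,HS}.

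\subsection{Comments}

The pattern (b) follows from projective determinacy by Moschovakis' periodicity theorems \cite[6C]{mosch}. The closest forcing results known to us, apart from \cite{KL}, are due to Hoffelner.

He obtained $\Sigma^1_n$ uniformization for all $n\ge2$ together with a large continuum and Martin's axiom, in models with a $\Delta^1_3$ wellordering \cite{Hlarge,HMA}. He forced $\Pi^1_3$ uniformization over $\rL$ in \cite{Hup} and combined it with $\Sigma$-uniformization at the higher levels in \cite{Hmixed}. In \cite{Hsep} he forced $\Pi^1_n$ uniformization over $\rL$ for any \emph{one} $n\ge3$, and noted that a global version could concern at most every other level. Theorem~\ref{mt} supplies all such global versions. The same paper has a model where both sides fail at all levels $n\ge3$. In \cite{H34} he obtained boldface $\Sigma^1_3$ uniformization with a failure of $\Sigma^1_4$ uniformization; the lightface version is proved there over a model with sharps. Finally, he proved in $\ZFC$ that a $\Delta^1_n$ wellordering precludes $\Pi^1_n$ reduction \cite{Hdelf}. So if $P$ is infinite, the absence of projective wellorderings already follows from (I).

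Several ideas below come from these papers. They are the predicates $\exists a\,\neg C(z,a)$ used to climb the hierarchy, the replacement of truth by possibility in permitted extensions, the invariance of possibility under products, and the use of a transfinite hierarchy of restrictions for $\Pi$-uniformization; see especially \cite{Hup,Hmixed,Hsep}. Our coding is a variant of almost disjoint coding \cite{JS} in the manner of Harrington \cite{har}, iterated with partial memory as in \cite{shelah}. Amalgamation and existential closure are borrowed from model theory, and the final symmetry argument is a standard one. We do not use the Jensen forcing of \cite{KL}.

What we add is a way to pass from one level to the next that preserves amalgamation. This makes the passage repeatable, and it also yields (III). The main difficulty is on the $\Pi$ side, where witnesses have to be selected without any global order of preference.

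\subsection{The structure of the paper}

Chapter~\ref{ch1} introduces the coding and the CCC forcing notions. Chapter~\ref{ch2} defines $n$-systems. These are classes of such forcing notions in which $\Sigma^1_n$ truth is stable, while one $\Sigma^1_{n+1}$ predicate is under our control. Chapter~\ref{ch3} turns an $n$-system into an $(n+1)$-system in which either $\Sigma^1_{n+1}$ uniformization holds or both sides fail. Chapter~\ref{ch4} turns an $n$-system into an $(n+2)$-system with $\Pi^1_{n+1}$ uniformization. Chapter~\ref{ch5} combines infinitely many such steps and proves Theorem~\ref{mt}.

\section{Basic constructions}\label{ch1}

Here we define the forcing notions from which everything is assembled. \textbf{We argue in $\rL$} until Section~\ref{key}.

\subsection{Codes}

Reals are elements of $2^\omega$; other countable objects are identified with reals recursively. Let $\ang{x,y}$ be a recursive bijection from pairs of reals onto reals. For $j<\omega$, let $j*x$ be the real $x$ prefixed by $j$ zeros and a one.

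Regard Cohen forcing as the set of finite partial maps $2^{<\omega}\to\omega$. Define $r_\alpha:2^{<\omega}\to\omega$ by recursion on $\alpha<\omega_1$. Take the least $\lambda>\alpha$ such that $\rL_\lambda\models\mathbf{ZF}^-$ and $\ang{r_\beta}_{\beta<\alpha}\in\rL_\lambda$, and let $r_\alpha$ be the $\le_\rL$-least function Cohen generic over $\rL_\lambda$. By the product lemma,
\begin{equation}\label{gen}
\text{if $\alpha\le\beta_1<\dots<\beta_k$, then $\ang{r_{\beta_1},\dots,r_{\beta_k}}$ is Cohen generic over $\rL_\alpha$.}
\end{equation}

Say that $d\in\omega^\omega$ is a \emph{code} for a real $z$ if, for each $\alpha<\omega_1$, we have $d(m)\ne r_\alpha(z\res m)$ for all but finitely many $m$. The set of all $r_\alpha$ is $\Sigma_1$ over $\rL_{\omega_1}$. Hence being a code is a $\Pi^1_2$ relation, by one parameter-free formula, in all extensions of $\rL$ that preserve $\omega_1$.

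\subsection{Schemes}

\begin{definition}
A \emph{scheme} is a set $K\sq\omega_2$ of cardinality at most $\aleph_1$, with a countable set $D_i\sq K$ and a nice $\dP_{D_i}$-name $z_i$ of a real attached to each $i\in K$. The relation $j\in D_i$ must be transitive and wellfounded. A set $J\sq K$ is \emph{initial} if $D_i\sq J$ for all $i\in J$; it is then a scheme itself.

For initial $J$, the forcing $\dP_J$ consists of the finite partial functions $p$ on $J$ with values $p(i)=(\sigma^p_i,A^p_i)$, where the \emph{stem} $\sigma^p_i$ is in $\omega^{<\omega}$ and $A^p_i\sq\omega_1$ is finite. The order is defined by recursion: $q\le p$ if $\dom p\sq\dom q$ and, for all $i\in\dom p$, we have $\sigma^p_i\sq\sigma^q_i$, $A^p_i\sq A^q_i$, and
\[
q\res D_i\Vdash_{\dP_{D_i}}\ \sigma^q_i(m)\ne r_\alpha(z_i\res m)
\quad\text{whenever $\alpha\in A^p_i$ and $\lh\sigma^p_i\le m<\lh\sigma^q_i$.}
\]
\end{definition}

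Let $\dB_J$ be the Boolean completion of $\dP_J$, let $G_J$ be the generic filter, and let $R_J$ be the set of reals of $\rL[G_J]$. Names forced to be equal are identified. Each level $2^m$ is finite, so a stem can always be lengthened by appending sufficiently large numbers, without changing the rest of the condition.

\begin{lemma}\label{basic}
Let $J,J'$ be initial in a scheme $K$, and let $I=J\cap J'$.
\begin{enumerate}
\item If $p\in\dP_K$, $q\in\dP_J$ and $q\le p\res J$, then $q\cup p\res(K\setminus J)$ is below $p$ and $q$. So $\dB_J$ is a complete subalgebra of $\dB_K$. Let $\pi_J(b)$ be the least element of $\dB_J$ above $b$.
\item $\dP_K$ is CCC. Each Boolean value and each name of a real comes from a countable initial set, and there are at most $\aleph_1$ names of reals.
\item If $b\in\dB_{J'}$, then $\pi_J(b)=\pi_I(b)$. Hence $\dB_J\cap\dB_{J'}=\dB_I$, and $R_J\cap R_{J'}=R_I$ is forced.
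\item Let $J_m\supseteq J$, $m<\omega$, be initial sets with the $J_m\setminus J$ pairwise disjoint. If $b_m\in\dB_{J_m}$ and $\pi_J(b_m)=b$ for all $m$, then $\bigvee_m b_m=b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) is immediate from the definition. For (ii), conditions with the same stems on their common domain are compatible. So the $\Delta$-system lemma gives CCC, and the rest follows by CH.

(iii) Let $p\in\dP_J$ and $p\le\pi_I(b)$. Then $p\res I\le\pi_I(b)$ by (i), so some $q\in\dP_{J'}$ is below both $b$ and $p\res I$. The condition $q\cup p\res(J\setminus I)$ is below $p$ and $b$. Thus $\pi_I(b)\le\pi_J(b)$, and the converse is clear. This equality says that $G_J$ and $G_{J'}$ are mutually generic over $\rL[G_I]$, which gives the last claim.

(iv) Given $p\le b$, choose $m$ with $\dom p\cap J_m\sq J$. Then $p\res J_m=p\res J\le b$ is compatible with $b_m$. So is $p$, by (i).
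\end{proof}

\subsection{The coding is exact}

\begin{lemma}\label{exact}
In $\rL[G_K]$, a real has a code iff it is one of the reals $z_i$, $i\in K$. If $K\setminus\{i\}$ is initial, then $R_K\ne R_{K\setminus\{i\}}$.
\end{lemma}

\begin{proof}
By density, the union $d_i$ of the generic stems at $i$ is a code for $z_i$. If $K\setminus\{i\}$ is initial, then $d_i$ is new, since any sufficiently large number can be appended to the stem.

Suppose that $p$ forces that $d$ is a code for $z$ and that $z\ne z_i$ for all $i$. Passing to an initial set, assume that $K$ is countable. Changing $z$ outside $p$, assume that \emph{every} condition forces $z\ne z_i$ for all $i$. Take a countable $M\prec\rL_{\omega_3}$ containing the scheme and the names $z,d$. Let $\alpha=M\cap\omega_1$, so that $M\cap\rL_{\omega_1}=\rL_\alpha$. Choose $q\le p$ and $m_0$ with
\[
q\Vdash\forall m\ge m_0\ \bigl(d(m)\ne r_\alpha(z\res m)\bigr).
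\]
Let $E$ consist of $\alpha$ and all ordinals above $\alpha$ in the sets $A^q_i$. Deleting the ordinals of $E$ from these sets, we get a condition $q^0\in M$.

Let $\Delta$ be the set of tuples $\ang{c_\beta}_{\beta\in E}$ of Cohen conditions for which there are $q'\le q^0$ and $m\ge m_0$ such that:
\begin{enumerate}[label=(\alph*)]
\item $q'$ decides $z\res m$, say as $\tau$, and forces $d(m)=c_\alpha(\tau)$;
\item if $i\in\dom q^0$, $\beta\in E$ and $\lh\sigma^{q^0}_i\le l<\lh\sigma^{q'}_i$, then $c_\beta$ is defined on $2^l$ and $q'$ forces $\sigma^{q'}_i(l)\ne c_\beta(z_i\res l)$.
\end{enumerate}
With the tuples indexed by the number $|E|$ instead of $E$, the set $\Delta$ belongs to $M$, hence to $\rL_\alpha$.

We check that $\Delta$ is dense. Take a tuple whose terms all have domain $2^{<\ell}$. Lengthen the stems of $q^0$ to length at least $\ell$, using numbers larger than all values of the $c_\beta$. Strengthen further to a condition $q'$ which, for some $m\ge\max(\ell,m_0)$, decides $d(m)$ and $z\res m=\tau$, and forces $z_i\res m\ne\tau$ for all $i\in\dom q^0$. Let $c_\alpha(\tau)$ be the decided value of $d(m)$. At all other new arguments needed for (b), let the $c_\beta$ take a value larger than every entry of every stem of $q'$. Then (a) and (b) hold.

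By \eqref{gen}, the tuple $\ang{r_\beta}_{\beta\in E}$ extends a member of $\Delta$, with witnesses $q',m$. Put the deleted ordinals back into $q'$. The resulting condition is below $q'$. It is below $q$ by (b), since a statement about $z_i$ forced by $q'$ is forced by $q'\res D_i$. By (a) it forces $d(m)=r_\alpha(z\res m)$, a contradiction.
\end{proof}

\subsection{Structures}

A \emph{structure} $s$ consists of a scheme $K_s$ and a family of names of partial functions from $R_{K_s}$ to itself, indexed by a set of \emph{labels} in $\rL$. We write $\dP_s,\dB_s,R_s,\pi_s$ for the objects attached to $K_s$. A \emph{reduct} is obtained by dropping some labels; an \emph{expansion} is the converse.

\textbf{Convention.} Assertions about the reals of a structure are meant to be forced by all conditions. A subset of $R_s$ is a $\dB_s$-name of such a subset. When we choose reals with some property, we do so in the extension and take a name by the maximum principle. Families of structures belong to $\rL$ and have cardinality at most $\aleph_1$.

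We write $s\sq t$ if $K_s$ is an initial part of the scheme $K_t$ and each function of $s$ is the restriction to $R_s$ of the corresponding function of $t$. Then $s$ is a \emph{substructure} of $t$, and $t$ is an \emph{extension} of $s$. In particular, \emph{a function undefined at a real of $s$ remains undefined there in $t$}.

A \emph{bound} of a family is a common extension of its members. A family is \emph{coherent} if any two members $s,t$ have a common substructure, denoted $s\cap t$, with scheme $K_s\cap K_t$. In this case $R_{s\cap t}=R_s\cap R_t$.

\begin{lemma}
Any family of substructures of one structure is coherent.
\end{lemma}

\begin{proof}
Let $s,t\sq u$ and $I=K_s\cap K_t$. Each function $f$ of $u$ maps $R_I$ into $R_s\cap R_t=R_I$. If $x,y$ are names over $I$, then $\bv{f(x)=y}\in\dB_s\cap\dB_t=\dB_I$. So $f\res R_I$ has a $\dB_I$-name.
\end{proof}

Chains are coherent too. The union of an increasing $\omega_1$-sequence of structures has no new reals, by Lemma~\ref{basic}(ii). It is therefore a structure, and a substructure of every bound of the sequence.

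Permutations of $\omega_2$ act on schemes, names and structures. All classes of structures below are invariant under them. If $s\sq t$ and $s\sq w$, we can \emph{move $w$ off $t$ over $s$}: apply a permutation that fixes $K_s$ pointwise, so that afterwards $K_w\cap K_t=K_s$. Then $\{t,w\}$ is coherent.

\section{Systems}\label{ch2}

This chapter isolates the properties to be carried from one projective level to the next.

\subsection{Systems and their refinements}

We write $R_s\prec_n R_t$ if $\Sigma^1_n$ formulas with parameters in $R_s$ are absolute between $R_s$ and $R_t$.

\begin{definition}
Let $n\ge2$. An \emph{$n$-system} is a permutation invariant set $\cC$ of structures with the same labels, together with a parameter-free $\Sigma^1_{n+1}$ formula $C(z)$, such that the following hold. Here $C_s$ is the set defined by $C$ in $R_s$.
\begin{enumerate}[label=(S\arabic*)]
\item If $s\sq t\in\cC$, then $s\in\cC$ and $R_s\prec_n R_t$. Consequently $C_s\sq C_t$.
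\item Every coherent family $\ang{s_i}$ in $\cC$, even the empty one, has a \emph{clean bound}, that is, a bound $u\in\cC$ with $C_u=\bigcup_iC_{s_i}$.
\item If $s\in\cC$ and $Z\sq R_s$, then $s$ has an extension $t\in\cC$ with $C_t=C_s\cup Z$ and $R_t\ne R_s$.
\end{enumerate}
A system $(\cC',C')$ \emph{refines} $(\cC,C)$ if each $s\in\cC'$ has a reduct $s^-\in\cC$, obtained by dropping the new labels, and
\begin{enumerate}[label=(L)]
\item if $\ang{s_i}$ is a coherent family in $\cC'$ and $u\in\cC$ is a clean bound of $\ang{s_i^-}$, then $\ang{s_i}$ has a bound $v\in\cC'$, clean with respect to $C'$, such that $u\sq v^-$.
\end{enumerate}
\end{definition}

Note that (L) and (S2) for $\cC$ imply (S2) for $\cC'$. By (S1) and (S2), the union of an increasing $\omega_1$-sequence in a system belongs to the system and is a clean bound.

\begin{lemma}\label{start}
The set of all schemes, with no labels, and the formula ``$0*z$ has a code'' form a $2$-system.
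\end{lemma}

\begin{proof}
(S1) is Shoenfield's theorem. For (S2), take the union of the schemes and apply Lemma~\ref{exact}. For (S3), add a new index $i$ for each name $x$ of a real over $K_s$. Let $D_i\sq K_s$ be a countable initial set supporting $x$ and $\bv{x\in Z}$. Let $z_i$ be $0*x$ if $x\in Z$, and $1*x$ otherwise. Apply Lemma~\ref{exact} again.
\end{proof}

\subsection{Saturation}

Suppose that a partially ordered set of \emph{states} is given. Each state $v$ has a scheme $K_v$ and finitely many sets $Q^l_v\sq R_v$. If $v\preccurlyeq w$, then $K_v$ is an initial part of $K_w$ and $Q^l_v\sq Q^l_w$. Call $v$ \emph{saturated} if $Q^l_w\cap R_v=Q^l_v$ for all $l$ and all $w\succcurlyeq v$.

\begin{lemma}\label{sat}
Suppose that every increasing sequence of states of length at most $\omega_1$ has an upper bound. Suppose also that for length $\omega_1$ there is an upper bound whose scheme is the union of the schemes. Then there is a saturated state above every state.
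\end{lemma}

\begin{proof}
Fix a state, a name $x$ of a real over it, and $l$. There is a later state beyond which $\bv{x\in Q^l}$ cannot be increased. Otherwise we would get a strictly increasing $\omega_1$-sequence of Boolean values in the algebra of a single scheme, contrary to CCC. Build an increasing $\omega_1$-sequence of states in which this is done for every $l$ and every name over every term. Its upper bound on the union of the schemes has no further names, so it is saturated.
\end{proof}

\section{Refining by one level}\label{ch3}

Fix an $n$-system $(\cC,C)$. We refine it to an $(n+1)$-system in two ways, called the \emph{positive} and the \emph{neutral} version, which we treat together.

\subsection{Closed structures}

Call a $\Pi^1_n$ formula $\psi(x,y)$ \emph{universal} if every parameter-free $\Pi^1_n$ formula $\chi(a,y)$ is provably equivalent to $\psi(k*a,y)$ for some $k$. Fix such a $\psi$. For $s\in\cC$ let $\dom_s\psi$ be the set of $x\in R_s$ with $R_s\models\exists y\,\psi(x,y)$. If $s\sq t$, then $R_s\prec_{n+1}R_t$ iff $\dom_s\psi=R_s\cap\dom_t\psi$. A \emph{Skolem function} for $s$ is a function included in $\psi$ with domain $\dom_s\psi$. Put
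\[
F_s=\{\ang{x,y}:0*\ang{x,y}\in C_s\},\qquad N_s=\{z\in R_s:1*z\notin C_s\}.
\]
In the positive version, $s\in\cC$ is \emph{correct} if $F_s$ is a function included in $\psi$. In the neutral version, all $s\in\cC$ are correct. A correct $s$ is \emph{closed} if $R_s\prec_{n+1}R_t$ for every correct $t\supseteq s$ with $N_s\sq N_t$.

\begin{lemma}\label{close}
If $u$ is correct and $N\sq N_u$, then there is a closed $v\supseteq u$ with $N_v=N$. In the positive version, $F_v$ can be made a Skolem function.
\end{lemma}

\begin{proof}
Let the states be the correct $v\supseteq u$ with $N\sq N_v$, ordered by $\sq$. A clean bound of a chain of states is a state. By Lemma~\ref{sat}, there is a state $v$ saturated for the sets $C_v$ and $\dom_v\psi$. It is closed, since every $t$ in the definition of closedness is a later state.

By (S3) we can add to $C_v$ all reals $1*z$ with $z\in R_v\setminus N$, and obtain a later state. So these reals are in $C_v$ already, and $N_v=N$. In the positive version we can likewise add $0*\ang{x,y}$, with one witness $y$, for each $x\in\dom_v\psi\setminus\dom F_v$. So there is no such $x$.
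\end{proof}

\subsection{The refined system}

Let $\cC'$ consist of the expansions of closed structures $s$ by a Skolem function. In the positive version this function must be $F_s$. Let $C'(z)$ be the $\Sigma^1_{n+2}$ formula $\exists a\,\neg C(1*(0*\ang{z,a}))$, so that
\[
C'_s=\{z:\exists a\ (0*\ang{z,a}\in N_s)\}.
\]

\begin{theorem}\label{one}
$(\cC',C')$ is an $(n+1)$-system refining $(\cC,C)$. In the positive version, lightface $\Sigma^1_{n+1}$ uniformization holds in $R_s$ for all $s\in\cC'$.
\end{theorem}

\begin{proof}
(S1) Let $s\sq t\in\cC'$. Then $s^-\in\cC$, and $R_s$ is closed under the Skolem function of $t$. So $R_s\prec_{n+1}R_t$, and $C_s,F_s,N_s$ are the restrictions of $C_t,F_t,N_t$ to $R_s$. Thus $s^-$ is correct and the function of $s$ is as required. It remains to show that $s^-$ is closed.

Let $w\supseteq s^-$ be correct with $N_s\sq N_w$. Move $w$ off $t^-$ over $s^-$, and let $u$ be a clean bound of $w$ and $t^-$. Since $R_w\cap R_t=R_s$ and $N_t\cap R_s\sq N_w$, we have $N_t\sq N_u$. In the positive version, if $x\in\dom F_w\cap\dom F_t$, then $x\in R_s$, so that $F_t(x)=F_s(x)=F_w(x)$. Hence $u$ is correct. As $t^-$ is closed, $R_s\prec_{n+1}R_t\prec_{n+1}R_u$. Together with $R_w\prec_nR_u$, this gives $R_s\prec_{n+1}R_w$.

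For (L) and (S3) we prove the following claim. \emph{Let $\ang{s_i}$ be coherent in $\cC'$, let $u$ be a clean bound of $\ang{s_i^-}$, and let $N'\sq R_u\setminus\bigcup_iR_{s_i}$. Then $\ang{s_i}$ has a bound $v\in\cC'$ with $u\sq v^-$ and $N_v=N'\cup\bigcup_iN_{s_i}$.}

By (S1) for $\cC'$, the sets $C_{s_i}$ and $C_{s_j}$ agree on $R_{s_i}\cap R_{s_j}$. The Skolem functions agree there too, by coherence. So $u$ is correct and $N:=N'\cup\bigcup_iN_{s_i}\sq N_u$. Take $v^-$ from Lemma~\ref{close}. Each $s_i^-$ is closed, so $R_{s_i}\prec_{n+1}R_v$. Therefore any Skolem function for $v^-$ that extends those of the $s_i$ makes $v$ a bound. There is such a function, and in the positive version $F_v$ is one. The claim is proved.

The case $N'=\varnothing$ gives (L). For (S3), let $s\in\cC'$ and $Z\sq R_s$. Take $u\supseteq s^-$ with $C_u=C_s$ and a real $a\in R_u\setminus R_s$. Apply the claim to $N'=\{0*\ang{z,a}:z\in Z\}$.

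Finally, in the positive version $F_s$ is a $\Sigma^1_{n+1}$ uniformization of $\psi$. To uniformize a relation $\exists y'\chi(a,y,y')$ with $\chi\in\Pi^1_n$, select the pair $\ang{y,y'}$ by $F_s$ and keep its first term.
\end{proof}

\subsection{Failure of uniformization}

In this section the version is neutral. Write $C(z)$ as $\exists y\,\theta(z,y)$ with $\theta\in\Pi^1_n$. For $j=1,2$ let $A_j$ be the $\Pi^1_{n+1}$ set $\{x:\neg C(1*(j*x))\}$. Thus $x\in A_j$ holds in $R_s$ iff $j*x\in N_s$. A \emph{clean extension} of $s\in\cC'$ is an extension $t\in\cC'$ with $C'_t=C'_s$.

\begin{lemma}\label{fail}
Let $s\in\cC'$ and $0\ne b\in\dB_s$. Consider formulas with parameters in $R_s$.
\begin{enumerate}
\item No $\Sigma^1_{n+1}$ formula is forced by $b$ to uniformize $\theta$ in $R_t$ for all clean extensions $t$ of $s$.
\item No two $\Pi^1_{n+1}$ formulas are forced by $b$ to define, in $R_t$ for all clean extensions $t$ of $s$, disjoint sets $A'_j\sq A_j$ with $A_1'\cup A_2'=A_1\cup A_2$.
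\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{close} and the closedness of $s^-$ give the following.
\begin{enumerate}[label=($*$)]
\item Let $s^-\sq w\in\cC$ and $N_s\sq N\sq N_w$, where $N\setminus N_s$ has no real of the form $0*x$. Then $s$ has a clean extension $t$ with $w\sq t^-$ and $N_t=N$.
\end{enumerate}
Fix $u\supseteq s^-$ in $\cC$ with $C_u=C_s$ and a real $a\in R_u\setminus R_s$.

(i) Suppose that $\chi$ is such a formula, and let $e=2*a$. Then $e\notin C_u$. By (S3) and $(*)$ there is a clean extension $t$ of $s$ with $u\sq t^-$ and $e\in C_t$. Below $b$, some $y\in R_t$ satisfies $\chi(e,y)$ and $\theta(e,y)$. It is not in $R_u$, as $e\notin C_u$.

Let $t'$ be a copy of $t^-$ moved off $t^-$ over $u$, and let $y'$ be the copy of $y$. Then $y\ne y'$ below $b$, because $R_t\cap R_{t'}=R_u$. A clean bound $w\in\cC$ of $t^-$ and $t'$ satisfies $N_s\sq N_w$. By $(*)$, it extends to a clean extension of $s$. There both $\chi(e,y)$ and $\chi(e,y')$ hold below $b$, by upward absoluteness. This is a contradiction.

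(ii) Suppose that there are such formulas. By $(*)$, take a clean extension $t$ with $u\sq t^-$ and $N_t=N_s\cup\{1*a,2*a\}$. By disjointness, some non-zero $b'\le b$ forces $a\notin A'_j$ in $R_t$ for a fixed $j$. Apply $(*)$ to $w=t^-$ and $N=N_s\cup\{j*a\}$. In the resulting clean extension, $a$ lies in $A_j$ and not in $A_{3-j}$. So $b$ forces $a\in A'_j$ there. But the $\Sigma^1_{n+1}$ statement $a\notin A'_j$ persists from $R_t$ below $b'$, a contradiction.
\end{proof}

\section{Refining by two levels}\label{ch4}

Again fix an $n$-system $(\cC,C)$. We now aim at $\Pi^1_{n+1}$ uniformization. The pair selected for a real $x$ will be the only pair $\ang{x,y}$ left out of $C$. We may select only pairs that cannot be refuted later, but what can be refuted depends on which selections are allowed. To break this circle, each selection carries an ordinal stage and is tested against the extensions that obey the rules of the earlier stages.

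\subsection{Staged structures}

Call the reals $1*x$ \emph{auxiliary} and all other reals \emph{principal}. Fix a $\Pi^1_{n+1}$ formula $\varphi(x,y)$ which is true whenever $x$ is auxiliary, and such that $\varphi(0*x,y)$ is a universal $\Pi^1_{n+1}$ formula. Auxiliary reals will serve only to define the next formula $C'$. We view each real $e$ as a pair $\ang{x,y}$, and write $\neg\varphi(e)$ as $\exists a\,\eta(e,a)$ with $\eta\in\Pi^1_n$.

A \emph{$\delta$-structure} $s$ is an expansion of some $s^-\in\cC$ by partial functions $F_\ve,H_\ve$, $\ve<\delta$, subject to two requirements. First, the $F_\ve$ have pairwise disjoint domains, and so do the $H_\ve$; let $F_s$ and $H_s$ be their unions. Second, $\eta(e,H_s(e))$ holds for all $e\in\dom H_s$. Thus $F_s$ selects witnesses and $H_s$ refutes pairs. For $\ve\le\delta$, let $s\res\ve$ be the reduct to the stages below $\ve$.

\begin{definition}
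A pair $e=\ang{x,y}$ is \emph{settled} in $s$ if $x$ is auxiliary, or $x\in\dom F_s$, or $e\in\dom H_s$. We say that $s$ is \emph{honest} if all pairs in $C_s$ are settled.

By recursion on $\rho$, say that $s$ has \emph{rank} at most $\rho$ if the unsettled pairs in $C_s$ are covered by the sets $R_v$, where $v$ ranges over the substructures of $s$ of rank less than $\rho$. We say that $s$ is \emph{founded} if it has a rank.
\end{definition}

Rank $0$ means honest. By Lemma~\ref{basic}(ii), at most $\aleph_1$ substructures $v$ are needed for the cover. Being settled is absolute between a structure and its substructures.

If $s\sq t$ and $t$ is founded, then so is $s$, with no larger rank. This follows by induction on the rank of $t$: replace each $v$ in the cover for $t$ by $v\cap s$.

\begin{definition}\label{tower}
We define sets $\cT_\delta$ of $\delta$-structures by recursion. Suppose that $\cT_\ve$ is defined and $s\in\cT_\ve$. Define $W_s,Y_s\sq R_s$ by
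\begin{align*}
\bv{e\notin W_s}&=\textstyle\bigvee_t\pi_s\bv{R_t\models\neg\varphi(e)},\\
\bv{x\in Y_s}&=\textstyle\bigvee_t\pi_s\bv{\exists y\in R_t\setminus R_s\ (\ang{x,y}\in W_t)},
\end{align*}
where $t$ ranges over the extensions of $s$ in $\cT_\ve$. These values respect equality of names, since $\pi_s(b\wedge c)=b\wedge\pi_s(c)$ for $b\in\dB_s$. So they do define subsets of $R_s$.

Pairs $\ang{x,y}\in W_s$ are \emph{secure}, and $y$ is then a \emph{secure witness} for $x$. Reals in $Y_s$ are \emph{ample}. A real $x$ is \emph{urgent} in $s$ if it has a secure witness in $R_s$, is not ample, and is not in $\dom F_s$. The ordinal $\ve$ is \emph{quiet} if every $s\in\cT_\ve$ is forced to have no urgent reals.

Now $\cT_\delta$ consists of the founded $\delta$-structures $s$ such that, for all $\ve<\delta$:
\begin{enumerate}[label=(T\arabic*)]
\item $s\res\ve\in\cT_\ve$;
\item every pair $\ang{x,F_\ve(x)}$ is secure in $s\res\ve$ and does not belong to $C_s$;
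\item if $\ve$ is not quiet, then $\dom F_\ve$ is the set of reals urgent in $s\res\ve$, and $H_\ve=\varnothing$.
\end{enumerate}
\end{definition}

Thus selection is compulsory for urgent reals and optional at quiet stages. A pair secure in $s$ satisfies $\varphi$ in $R_s$, so it is not in $\dom H_s$.

\subsection{Bounds and invariance}

\begin{lemma}\label{inv}
The following hold for every $\delta$.
\begin{enumerate}
\item $\cT_\delta$ is closed under substructures.
\item Let $\ang{s_i}$ be coherent in $\cT_\delta$, and let $u\in\cC$ be a bound of $\ang{s_i^-}$. Suppose that $C_u\sq\bigcup_iR_{s_i}$ and that $C_u$ is disjoint from each $F_{s_i}$. Then $u$ expands to a bound $v\in\cT_\delta$ of $\ang{s_i}$ in which every auxiliary real of $\dom F_v$ belongs to some $\dom F_{s_i}$. The hypotheses on $u$ hold for every clean bound.
\item If $s\sq t$ in $\cT_\delta$, then a member of $R_s$ is secure, ample, or urgent in $s$ iff it is so in $t$.
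\item Auxiliary reals are ample, and hence never urgent, in every $s\in\cT_\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume the lemma for all $\ve<\delta$.

(i) Foundedness passes to substructures. So do (T1)--(T3), by (i) and (iii) at the stages $\ve<\delta$, and because $s\sq t$ implies $C_s\sq C_t$.

(ii) We construct a bound $v\res\ve\in\cT_\ve$ of $\ang{s_i\res\ve}$ by recursion on $\ve\le\delta$. Each $v\res\ve$ is automatically founded, since $C_u$ is covered by the reals of its founded substructures $s_i\res\ve$. So nothing has to be done at limits.

Given $v\res\ve$, let $F_\ve$ and $H_\ve$ be the unions of the corresponding functions of the $s_i$. By coherence they are functions with the right restrictions. If $\ve$ is not quiet, also let $F_\ve$ select a secure witness for each real $x\notin\bigcup_iR_{s_i}$ urgent in $v\res\ve$. Such an $x$ is principal by (iv), and the selected pair is outside $\bigcup_iR_{s_i}\supseteq C_u$. Now (T2) and (T3) follow from (iii) at $\ve$.

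For the last assertion, a pair in $F_{s_i}\cap C_{s_j}$ would lie in $R_{s_i}\cap R_{s_j}$. It would then be in $F_{s_j}$, contrary to (T2).

(iii) Let $e$ be a name over $s$. Extensions of $t$ extend $s$, and $\pi_t(c)\le\pi_s(c)$ for all $c$. So $\bv{e\notin W_t}\le\bv{e\notin W_s}$. Conversely, let $s\sq w\in\cT_\delta$. Move $w$ off $t$ over $s$, and take a bound $v\in\cT_\delta$ of $t$ and $w$, by (S2) and (ii). If $\neg\varphi(e)$ holds in $R_w$, then it holds in $R_v$. Hence, by Lemma~\ref{basic}(iii),
\[
\pi_s\bv{R_w\models\neg\varphi(e)}=\pi_t\bv{R_w\models\neg\varphi(e)}\le\bv{e\notin W_t}.
\]
Thus $W_s=W_t\cap R_s$.

The same two inequalities give $Y_s=Y_t\cap R_s$. For the second one, use the invariance of security just proved and the inclusion $R_w\setminus R_s\sq R_v\setminus R_t$. Finally, if $x\in R_s$ is not ample, then all its secure witnesses in $R_t$ lie in $R_s$. So urgency is invariant as well.

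(iv) All pairs with an auxiliary first term are secure. By (S3) with $Z=\varnothing$ and (ii), $s$ has an extension in $\cT_\delta$ with a new real.
\end{proof}

A bound obtained by (ii) from a clean bound in $\cC$ will be called a \emph{clean bound in $\cT_\delta$}. We also need bounds of chains whose terms have different lengths.

\begin{lemma}\label{chain}
Let $v_\alpha\in\cT_{\delta_\alpha}$, $\alpha<\lambda\le\omega_1$, be honest, with $\delta_\alpha\le\delta_\beta$ and $v_\alpha\sq v_\beta\res\delta_\alpha$ for $\alpha<\beta$. Let $\delta=\sup_\alpha\delta_\alpha$. Then any clean bound $u$ of $\ang{v_\alpha^-}$ expands to an honest $v\in\cT_\delta$ with $v_\alpha\sq v\res\delta_\alpha$ for all $\alpha$. Every auxiliary real of $\dom F_v$ belongs to some $\dom F_{v_\alpha}$.
\end{lemma}

\begin{proof}
If the supremum is attained, apply Lemma~\ref{inv}(ii) to a final segment of the chain. Otherwise repeat its recursion, using at stage $\ve$ the final segment $\{\alpha:\delta_\alpha>\ve\}$. The structure $u$ is a clean bound for each such segment. In both cases $v$ is honest, hence founded, because $C_u=\bigcup_\alpha C_{v_\alpha}$.
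\end{proof}

\subsection{Quiet stages}

\begin{lemma}\label{wait}
An honest $s\in\cT_\delta$ expands, for any $\delta'>\delta$, to an honest member of $\cT_{\delta'}$ in which the new stages select witnesses only for principal reals.
\end{lemma}

\begin{proof}
Do nothing at quiet stages. At any other stage, select a secure witness $y$ for each urgent $x$. Then $x$ is principal and not yet in $\dom F$, and $\ang{x,y}\notin\dom H$. So this pair is not yet settled. By honesty it is not in $C_s$, as (T2) requires. Honesty persists, so all these expansions are founded.
\end{proof}

\begin{lemma}\label{quiet}
There are arbitrarily large quiet ordinals.
\end{lemma}

\begin{proof}
Suppose that no $\delta\ge\gamma$ is quiet. For each such $\delta$ take $s_\delta\in\cT_\delta$ which has an urgent real with non-zero Boolean value. The pairs $(s_\delta\res\gamma,F_{s_\delta})$ range over a set. So the same pair occurs for some $\delta<\delta'$.

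By (T3), at a stage $\ve\ge\gamma$ the function $F_\ve$ is the restriction of $F$ to the reals urgent at that stage, and $H_\ve$ is empty. Induction on $\ve$ therefore gives $s_{\delta'}\res\delta=s_\delta$. By (T3) at $\delta$, the urgent reals of $s_\delta$ belong to $\dom F_{s_{\delta'}}=\dom F_{s_\delta}$. This contradicts the definition of urgency.
\end{proof}

\subsection{Settling a structure}

The next lemma is the key point. At a quiet stage every structure has an honest extension, and by Lemma~\ref{wait} such an extension survives all later stages.

\begin{lemma}\label{settle}
Let $\delta$ be quiet and $t\in\cT_\delta$. There is an honest $t^*\in\cT_{\delta+1}$ with $t\sq t^*\res\delta$ such that:
\begin{enumerate}
\item every pair in $R_t$ not secure in $t$ belongs to $\dom H_{t^*}$;
\item every principal real with a secure witness in $t$ belongs to $\dom F_{t^*}$;
\item the function $F_\delta$ of $t^*$ is defined only at principal reals.
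\end{enumerate}
\end{lemma}

\begin{proof}
We build an increasing chain $u_\alpha\in\cT_\delta$, $\alpha\le\omega_1$, and increasing families $\cB_\alpha$ of substructures of $u_\alpha$, called \emph{bases}. Put $X_\alpha=\bigcup_{s\in\cB_\alpha}R_s$. We maintain the following.
\begin{enumerate}[label=(\arabic*)]
\item Every unsettled pair in $C_{u_\alpha}$ belongs to $X_\alpha$.
\item $X_\beta\cap R_{u_\alpha}=X_\alpha$ for $\alpha<\beta$.
\end{enumerate}
Start with $u_0=t$ and $\cB_0=\{t\}$. At limits take a clean bound, and the union of the families.

Each successor step is an \emph{attachment}. Its data are a base $s\in\cB_\alpha$, an extension $w\in\cT_\delta$ of $s$, a substructure $v\sq w$, and a family $\cF$ of substructures of $v$ whose reals cover the unsettled pairs in $C_v$. Move $w$, along with $v$ and $\cF$, off $u_\alpha$ over $s$. Then $\{u_\alpha,v\}$ is coherent, with common part $v\cap s$. Let $u_{\alpha+1}$ be a clean bound of it, and put $\cB_{\alpha+1}=\cB_\alpha\cup\cF$. Property (1) persists by cleanness. Property (2) persists because $R_v\cap R_{u_\alpha}\sq R_s\sq X_\alpha$.

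Write $u=u_{\omega_1}$ and $X=X_{\omega_1}$. There are two kinds of tasks, each consisting of countably many attachments. By bookkeeping we perform them for every base $s$ that ever appears and every name of a real over $s$.

\emph{Task A, for a name $e$.} By CCC, countably many extensions $w$ of $s$ suffice to compute the join $\bv{e\notin W_s}$. Attach each of them infinitely many times, with $v=w$ and $\cF=\{w\}$. By Lemma~\ref{basic}(iv), we obtain:
\begin{enumerate}[label=(A)]
\item if $e\in R_s$ is not secure, then $\varphi(e)$ is false in $R_u$.
\end{enumerate}

\emph{Task B, for a name $x$.} Let $s\sq w\in\cT_\delta$. For each $v\sq w$ fix a family $\cF_v$ of substructures of $v$, of rank smaller than that of $v$, whose reals cover the unsettled pairs in $C_v$. Let $c(w,v)$ be the Boolean value of the statement
\[
\text{some pair $\ang{x,y}\in W_v$ lies outside $R_s$ and outside all $R_{v'}$, $v'\in\cF_v$.}
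\]
This value belongs to the algebra of the scheme $K_s\cup K_v$.

Suppose that, in a generic extension, $x$ has a secure witness $y\in R_w\setminus R_s$. Choose $v\sq w$ of least rank with $\ang{x,y}\in R_v$. By minimality and Lemma~\ref{inv}(iii), the displayed statement holds for this $v$. It follows that
\[
\bv{x\in Y_s}\le\textstyle\bigvee_{w,v}\pi_s\,c(w,v).
\]
Countably many pairs $w,v$ suffice for this join. Attach each of them infinitely many times, with $\cF=\cF_v$.

By Lemma~\ref{basic}(iv), if $x$ is ample then the displayed statement holds for one of the attached copies of some $v$, attached at step $\alpha$, say. The pair it provides is in $R_v\setminus R_s$, hence outside $R_{u_\alpha}$. It is also outside the new bases. So it is not in $X_{\alpha+1}$, and by (2) it is not in $X$. We obtain:
\begin{enumerate}[label=(B)]
\item if $x\in R_s$ is ample, then there is a secure pair $\ang{x,y}\in R_u\setminus X$.
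\end{enumerate}

Now expand $u$ to $t^*$. Let $H_\delta$ refute every pair outside $\dom H_u$ for which $\varphi$ is false in $R_u$. For each principal $x\notin\dom F_u$ that has a secure witness $y$ with $\ang{x,y}\notin C_u$, let $F_\delta(x)$ be such a $y$. Then (T2) and (iii) hold, and (T3) is vacuous at $\delta$.

Consider a pair $e=\ang{x,y}\in X$, say $e\in R_s$ for a base $s$. If $e$ is not secure, then $e\in\dom H_{t^*}$ by (A). Suppose that $e$ is secure, $x$ is principal, and $x\notin\dom F_u$. As $\delta$ is quiet, $x$ is not urgent in $s$, so it is ample. By (B) there is a secure pair $\ang{x,y'}\notin X$. This pair is unsettled in $u$, so by (1) it is not in $C_u$. Hence $x\in\dom F_\delta$.

This proves (i) and (ii), since $R_t\sq X$. It also shows that every pair in $X$ is settled in $t^*$. By (1), $t^*$ is honest. So it is founded and belongs to $\cT_{\delta+1}$.
\end{proof}

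\subsection{The refined system}

Let $\Theta$ be the supremum of the first $\omega_2$ quiet ordinals (Lemma~\ref{quiet}). It has cofinality $\omega_2$.

\begin{definition}\label{fin}
Let $\cC'$ consist of all $s\in\cT_\Theta$ with the following two properties.
\begin{enumerate}[label=(\alph*)]
\item There is $\gamma<\Theta$ such that $F_\ve=H_\ve=\varnothing$ for all $\ve\ge\gamma$, and such that for every quiet $\delta\in[\gamma,\Theta)$ the following hold in $s\res\delta$: every pair outside $\dom H_s$ is secure, and no principal real outside $\dom F_s$ is ample or has a secure witness.
\item $C_s$ is the set of all pairs in $R_s$ outside $F_s$.
\end{enumerate}
Let $N_s$ be the set of auxiliary reals of $R_s$ outside $\dom F_s$. Let $C'(z)$ be the $\Sigma^1_{n+3}$ formula $\exists a\,\forall y\ C(\ang{1*\ang{z,a},y})$. By (b),
\[
C'_s=\{z:\exists a\ (1*\ang{z,a}\in N_s)\}.
\]
\end{definition}

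\begin{theorem}\label{two}
$(\cC',C')$ is an $(n+2)$-system refining $(\cC,C)$. Lightface $\Pi^1_{n+1}$ uniformization holds in $R_s$ for all $s\in\cC'$.
\end{theorem}

\begin{proof}
If $s\in\cT_\Theta$ satisfies (a), then all its pairs are settled, and the following hold in $R_s$:
\begin{equation}\label{truth}
\varphi(e)\iff e\notin\dom H_s;\qquad
\exists y\,\varphi(x,y)\iff x\in\dom F_s\quad\text{for principal $x$}.
\end{equation}
Moreover $F_s\sq\varphi$ by (T2). If (b) holds too, then $F_s$ is the $\Pi^1_{n+1}$ set defined by $\neg C$. It uniformizes the universal relation $\varphi(0*x,y)$. This proves the second assertion.

(S1) Let $s\sq t\in\cC'$. By Lemma~\ref{inv}(i),(iii), $s$ belongs to $\cT_\Theta$ and satisfies (a). By \eqref{truth} and the universality of $\varphi$, we get $R_s\prec_{n+2}R_t$. So $s$ inherits (b) as well.

As in Theorem~\ref{one}, the rest follows from a claim. \emph{Let $\ang{s_i}$ be coherent in $\cC'$, let $u$ be a clean bound of $\ang{s_i^-}$, and let $N'\sq R_u\setminus\bigcup_iR_{s_i}$ consist of auxiliary reals. Then $\ang{s_i}$ has a bound $v^*\in\cC'$ with $u\sq(v^*)^-$ and $N_{v^*}=N$, where $N=N'\cup\bigcup_iN_{s_i}$.}

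Indeed, $N'=\varnothing$ gives (L). For (S3), take $u\supseteq s^-$ with $C_u=C_s$ and a new real $a$, and put $N'=\{1*\ang{z,a}:z\in Z\}$.

To prove the claim, choose one $\gamma<\Theta$ that witnesses (a) for all $s_i$. By Lemma~\ref{inv}(ii), $u$ expands to a bound $u_0\in\cT_\gamma$ of $\ang{s_i\res\gamma}$. It is honest, and $N\cap\dom F_{u_0}=\varnothing$.

A \emph{state} is an honest $v\in\cT_\delta$, where $\gamma\le\delta<\Theta$, with $u_0\sq v\res\gamma$ and $N\cap\dom F_v=\varnothing$. For states $v\in\cT_\delta$ and $v'\in\cT_{\delta'}$, put $v\preccurlyeq v'$ if $\delta\le\delta'$ and $v\sq v'\res\delta$. Lemma~\ref{chain} verifies the hypotheses of Lemma~\ref{sat}. So there is a state $v\in\cT_\delta$ saturated for the sets $\dom F_v$, $\dom H_v$ and $C_v$.

Expand $v$ to $v^*\in\cT_\Theta$ by Lemma~\ref{wait}. Each $v^*\res\delta'$, $\delta\le\delta'<\Theta$, is a later state. By saturation, all functions of $v^*$ at the stages from $\delta$ on are empty. We check four things.

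\emph{Property} (a), \emph{with $\delta$ in the role of $\gamma$.} Let $\delta'\in[\delta,\Theta)$ be quiet, and let $t\in\cT_{\delta'}$ be any extension of $v^*\res\delta'$. The structure $t^*$ of Lemma~\ref{settle} is a state later than $v$. Here $N\cap\dom F_{t^*}=\varnothing$, because $N\sq R_v$ and stage $\delta'$ selects only for principal reals. By saturation, the pairs in $R_v$ that are not secure already belong to $\dom H_v$. Likewise, the principal reals in $R_v$ with a secure witness in $t$ already belong to $\dom F_v$. As $t$ was arbitrary, (a) follows. In particular, all pairs in $R_v$ are settled in $v$.

\emph{Property} (b). By (S3) and Lemma~\ref{inv}(ii), $v$ has an extension $t\in\cT_\delta$ in which $C_t$ is the set of all pairs in $R_v$ outside $F_v$. This $t$ is honest, so it is a later state. By saturation $C_v=C_t$.

\emph{The equality $N_{v^*}=N$.} We have $N\sq N_{v^*}$, since $v$ is a state. Take a quiet $\delta'\in[\delta,\Theta)$, and an extension $t\in\cT_{\delta'}$ of $v^*\res\delta'$ with $C_t=C_v$ and a real $y\notin R_v$. Put $F_{\delta'}(x)=y$ for all $x\in N_{v^*}\setminus N$, and $H_{\delta'}=\varnothing$. The selected pairs are secure and lie outside $R_v\supseteq C_t$. So we get a later state, and by saturation there is no such $x$.

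\emph{The inclusions $s_i\sq v^*$.} We show $s_i\res\ve\sq v^*\res\ve$ by induction on $\ve\ge\gamma$. Limit steps are clear. For the successor step, we must see that the functions $F_\ve,H_\ve$ of $v^*$ are nowhere defined on $R_{s_i}$.

If $\ve$ is not quiet, then $s_i\res\ve$ has no urgent reals, by (a) and (T3). So Lemma~\ref{inv}(iii) and (T3) for $v^*$ give the result. Now let $\ve$ be quiet. Pairs in $R_{s_i}\setminus\dom H_{s_i}$ are secure by (a), so $H_\ve$ does not refute them. Principal reals in $R_{s_i}\setminus\dom F_{s_i}$ have no secure witness in $v^*\res\ve$, again by (a), so $F_\ve$ is undefined at them. Auxiliary reals in $R_{s_i}\setminus\dom F_{s_i}$ belong to $N$. The remaining arguments received their values before stage $\gamma$. This proves the claim.
\end{proof}

\section{The model}\label{ch5}

We now combine the refinements according to an admissible pair $S,P\in\rL$, fixed from here on.

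\subsection{The limit class}

Define $n_j$-systems $\cC_j$, each refining the previous one, with $n_j\notin P$. Let $\cC_0$ be the $2$-system of Lemma~\ref{start}. Given $\cC_j$, put $n=n_j$.
\begin{itemize}[itemsep=0pt]
\item If $n+1\in P$, apply Theorem~\ref{two}. Then $n_{j+1}=n+2\in S$.
\item If $n+1\in S$, apply the positive version of Theorem~\ref{one}.
\item Otherwise apply its neutral version.
\end{itemize}
In the last two cases $n_{j+1}=n+1$. Let $\cC_\omega$ consist of the structures $s$, with the labels of all the $\cC_j$, whose reduct $s|j$ to the labels of $\cC_j$ belongs to $\cC_j$ for each $j$. By (S1),
\begin{equation}\label{elem}
\text{if $s\sq t$ in $\cC_\omega$, then $R_s\prec_nR_t$ for all $n$.}
\end{equation}

\begin{lemma}\label{limit}
Let $\ang{s_i}$ be coherent in $\cC_\omega$, and let $u\in\cC_j$ be a clean bound of $\ang{s_i|j}$. Then $\ang{s_i}$ has a bound $v\in\cC_\omega$ with $u\sq v|j$.
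\end{lemma}

\begin{proof}
We define $u^\alpha_m\in\cC_m$ for $\alpha<\omega_1$ and $j\le m<\omega$, with $u^\alpha_m\sq u^\alpha_{m+1}|m$. Put $u^0_j=u$. Using (L) repeatedly, let $u^0_m$ be a clean bound of $\ang{s_i|m}$ for each $m>j$.

For $\alpha>0$, the family $\cU_m=\{u^\beta_l|m:\beta<\alpha,\ l\ge m\}$ is a chain in $\cC_m$. Let $u^\alpha_j$ be a clean bound of $\cU_j$. Suppose that $u^\alpha_m$ is a clean bound of $\cU_m$. The reducts of the members of $\cU_{m+1}$ are cofinal in $\cU_m$, so $u^\alpha_m$ is a clean bound of them too. By (L), there is a clean bound $u^\alpha_{m+1}$ of $\cU_{m+1}$ with $u^\alpha_m\sq u^\alpha_{m+1}|m$.

The union $v_m=\bigcup_{\alpha<\omega_1}u^\alpha_m$ belongs to $\cC_m$. We have $v_{m+1}|m=v_m$, because $u^\alpha_m\sq u^\alpha_{m+1}|m\sq u^{\alpha+1}_m$. So the $v_m$ are the reducts of one structure $v\in\cC_\omega$, which is as required.
\end{proof}

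By (S2) and (S3) for $\cC_0$, it follows that $\cC_\omega$ is non-empty, that its coherent families have bounds in it, and that each of its members has an extension in it with a new real.

\begin{lemma}\label{pattern}
If $s\in\cC_\omega$, then \textup{(I)} and \textup{(II)} of Theorem~\ref{mt} hold in $R_s$.
\end{lemma}

\begin{proof}
We have $R_s=R_{s|j}$ for all $j$. So (I) follows from Theorems~\ref{one} and~\ref{two} and the first two classical laws. By the third law, (II) holds at the levels in $S\cup P$.

Any other level is $n+1=n_j$ for a system $\cC_j$ obtained by the neutral version. Suppose that some $b\ne0$ forces that, in $R_s$, certain formulas with parameters uniformize $\theta$, or reduce the pair $A_1,A_2$, as in Lemma~\ref{fail}. Let $t\in\cC_j$ be a clean extension of $s|j$. By Lemma~\ref{limit} there is $v\in\cC_\omega$ with $s\sq v$ and $t\sq v|j$. By \eqref{elem}, $b$ forces the same assertion in $R_v$. The assertion is a universally quantified Boolean combination of $\Sigma^1_{n+1}$ formulas, and $R_t\prec_{n+1}R_v$. So $b$ forces it in $R_t$. This contradicts Lemma~\ref{fail}.

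Thus boldface $\Sigma^1_{n+1}$ uniformization and boldface $\Pi^1_{n+1}$ reduction fail. Since uniformization implies reduction, (II) follows.
\end{proof}

\subsection{The generic extension}\label{key}

As $\aleph_2^{\aleph_1}=\aleph_2$, we can choose a non-empty permutation invariant set $\dQ\sq\cC_\omega$ of cardinality $\aleph_2$ with two closure properties. Every coherent family in $\dQ$ has a bound in $\dQ$, and every member of $\dQ$ has an extension in $\dQ$ with a new real. Order $\dQ$ so that extensions are stronger. Chains of length less than $\omega_2$ have bounds. Hence $\dQ$ adds no $\omega_1$-sequences of ordinals and preserves all cardinals.

Let $\Gamma\sq\dQ$ be generic over $\rL$, and put $K=\bigcup_{s\in\Gamma}K_s$. This is a scheme in $\rL[\Gamma]$, except for its cardinality. The proof of Lemma~\ref{basic} shows that $\dP_K$ is CCC there, and that each $\dP_s$, $s\in\Gamma$, is a complete subforcing. Let $G\sq\dP_K$ be generic over $\rL[\Gamma]$. Our model is the cardinal-preserving extension $\rL[\Gamma][G]$. Let $R$ be its set of reals.

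\begin{lemma}\label{union}
$R=\bigcup_{s\in\Gamma}R_s$, and $R_s\prec_nR$ for all $s\in\Gamma$ and all $n$.
\end{lemma}

\begin{proof}
A nice $\dP_K$-name of a real is countable. It therefore belongs to $\rL$, and by the closure of $\dQ$ it is a $\dP_s$-name for some $s\in\Gamma$. The family $\Gamma$ is directed, so the second claim follows from \eqref{elem} by the elementary chain argument.
\end{proof}

\subsection{Non-wellorderability}

\begin{theorem}\label{nwo}
In $\rL[\Gamma][G]$, for every real $a$ there is a real not definable from $a$ and ordinals.
\end{theorem}

\begin{proof}
The pairs $(s,p)$ with $s\in\dQ$ and $p\in\dP_s$ are dense in the two-step iteration. Permutations of $\omega_2$ in $\rL$ act on this dense set as automorphisms.

Suppose that $(s,p)$ forces every real to be ordinal definable from $a$. We may assume that $a$ is a name over $s$. Take an extension of $s$ in $\dQ$ with a name $y$ of a real outside $R_s$. Strengthening further, find $(t,q)\le(s,p)$, a formula $\chi$ and an ordinal $\beta$ such that $y$ is a name over $t$ and
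\[
(t,q)\Vdash\text{$y$ is the only real satisfying $\chi(y,a,\beta)$.}
\]
Let $h$ be a permutation which fixes $K_s$ pointwise and satisfies $K_{ht}\cap K_t=K_s$. Then $(ht,hq)$ forces the same about $hy$. The coherent family $\{t,ht\}$ has a bound $u\in\dQ$. The conditions $q$ and $hq$ agree on $K_s$, so $(u,q\cup hq)$ is below both $(t,q)$ and $(ht,hq)$. It forces $y=hy$, and hence $y\in R_t\cap R_{ht}=R_s$. This contradicts the choice of $y$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{mt}]
In $\rL[\Gamma][G]$, claims (I) and (II) hold by Lemmas~\ref{pattern} and~\ref{union}. A wellordering of the reals definable from a real $a$ and ordinals would make every real ordinal definable from $a$. So (III) holds by Theorem~\ref{nwo}.

For the last assertion, take any $s\in\Gamma$. The model $\rL[G\cap\dP_s]$ is a generic extension of $\rL$ by a CCC forcing of cardinality $\aleph_1$, so it satisfies GCH. It satisfies (I) and (II) by Lemma~\ref{pattern}. If a projective formula with a parameter in $R_s$ defined a wellordering of $R_s$, then by Lemma~\ref{union} it would define a wellordering of $R$, contrary to (III).
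\end{proof}

\end{document}
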